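\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}

\title{$L^1$-Stability of Planar Viscous Shocks\\ in Several Space Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every planar shock profile of a scalar viscous conservation law on $\R^d$, $d\ge2$, is stable under arbitrarily large integrable perturbations. Up to an error that vanishes in $L^1$, the solution depends only on the mass of the perturbation, and it converges to the profile in $L^1$ exactly when this mass is zero. The flux and the shock are arbitrary, so this extends the one-dimensional theorem of Freist\"uhler and Serre to all dimensions. Along a Lax shock the mass spreads as a Gaussian. Along a generic sonic shock in the plane it spreads on the scale $t^{2/3}$, according to a stable law of index $3/2$. To identify these two profiles we adapt a normal form method developed by Hoffman, Hupkes and Van Vleck for bistable lattice equations.
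\end{abstract}

\section{Introduction}

Fix $d\ge 2$, put $n=d-1$ and write $x=(\xi,y)\in\R\times\R^n$. This paper concerns the viscous conservation law
\begin{equation}\label{eq:cl}
 \partial_t u+\dv f(u)=\Delta u,\qquad x\in\R^d,
\end{equation}
with a smooth flux $f=(F,G):\R\to\R\times\R^n$. If $f(0)=f(1)=0$ and $F>0$ on $(0,1)$, then \eqref{eq:cl} has a stationary solution $U(\xi)$ with
\begin{equation}\label{eq:prof}
 U'=F(U),\qquad U(-\infty)=0,\qquad U(+\infty)=1 .
\end{equation}
Every non-constant bounded planar travelling wave of a scalar viscous conservation law takes this form after a rotation, an affine change of $u$ and a passage to the frame moving with the Rankine--Hugoniot velocity $[f]/[u]$. One speaks of a \emph{Lax shock} if $F'(0)>0>F'(1)$ and of a \emph{sonic shock} otherwise.

The flow of \eqref{eq:cl} contracts $L^1$ distances, which makes $U+L^1(\R^d)$ the natural phase space. Our aim is to determine the large time behaviour of all bounded solutions in this space. We show that
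\begin{equation}\label{eq:goal}
 \norm{u(t)-U-m\,U'(\xi)K_t(y)}_{L^1(\R^d)}\to0,\qquad m=\int_{\R^d}(u(0)-U)\,dx,
\end{equation}
where the probability densities $K_t$ depend only on the shock.

\subsection*{Shocks in One Dimension}
The stability theory for $d=1$ starts with Il'in and Oleinik \cite{IO}. Osher and Ralston \cite{OR} obtained $L^1$ convergence for data confined between the end states. The definitive result is due to Freist\"uhler and Serre \cite{FS}: for any flux and any profile, a solution that starts in $U+L^1(\R)$ converges in $L^1$ to the translate of $U$ with the same mass. We refer to \cite{Ser} for a survey. The argument relies on the compactness of orbits that are trapped between two translates of $U$.

\subsection*{Shocks in Several Dimensions}
This compactness survives if the transverse variables are periodic; see \cite{DK} for $L^1$ results and \cite{KVW,KO} for $L^2$ results in that setting. It is lost on the whole space. No translate of $U$ other than $U$ itself lies in $U+L^1(\R^d)$, so the mass has to travel along the front to infinity.

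Goodman \cite{Go} proved stability on the whole space for weak shocks and small perturbations. Goodman and Miller \cite{GM} and Hoff and Zumbrun \cite{HZ} found that the deformation of the front is governed by a heat equation with an enhanced diffusion coefficient. The results in \cite{HZ} allow Lax shocks of any strength, but require small localized perturbations. Shi and Wang \cite{SW} obtained decay estimates for large perturbations in two dimensions under additional hypotheses. To our knowledge, the analogue on $\R^d$ of the theorem in \cite{FS} has remained open, even for Lax shocks.

\subsection*{The Program}
We write $u=U(\xi+\theta)$ and regard $\theta$ as a local phase. It satisfies
\begin{equation}\label{eq:phase}
 \partial_t\theta=\Delta\theta+F'(u)\big(\partial_\xi\theta+|\nabla\theta|^2\big)-G'(u)\cdot\nabla_y\theta .
\end{equation}
For bistable fronts, Berestycki, Hamel and Matano \cite{BHM} controlled large disturbances with a phase that depends on $(y,t)$ alone and diffuses along the front. Such a phase does not fit \eqref{eq:phase}, because the coefficient of $\nabla_y\theta$ varies across the front.

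Hoffman, Hupkes and Van Vleck \cite{HHV} met the same obstruction on the square lattice. Their remedy, which we use to identify $K_t$, is a normal form. They add correctors that remove the non-constant coefficients of the linear terms and of the quadratic terms in the phase, until the residual is integrable in time. That residual is then absorbed by the damping at the two end states. Here there is no such damping, and for sonic shocks the usual correctors can fail to be integrable. We therefore let the $L^1$ contraction absorb the residuals and proceed in two stages.

\paragraph{Nonlinear terms.} These can be removed exactly. We evaluate solutions of the adjoint linearized equation at the shifted point $\xi+\theta$. The remainder is then bounded by the dissipation of a relative entropy, and so it is integrable in time for data of any size. The entropy is a superposition of Kruzhkov entropies relative to the translates of $U$, and the identity is related to kinetic formulations of conservation laws \cite{LPT,Dal}.

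\paragraph{Linear terms.} One corrector, combined with a coupling argument in the style of \cite{LR,CW}, shows that the linearized flow forgets everything except the mass. This proves \eqref{eq:goal}. A two-term expansion as in \cite{HHV} then identifies $K_t$. For sonic shocks the expansion proceeds in half-integer powers of the transverse frequency. Stable limits of this kind are known for kinetic Fokker--Planck equations with heavy-tailed equilibria \cite{LP,FT}.

\subsection*{Organization}
The results are stated in \S\ref{sec:mr} and some preparations are made in \S\ref{sec:pre}. The linearized equation is studied in \S\ref{sec:lin} and the nonlinear terms in \S\ref{sec:large}. We combine the two in \S\ref{sec:proof}, compute $K_t$ in \S\ref{sec:prof} and comment on the scope of the results in \S\ref{sec:disc}.

\section{Main Results}\label{sec:mr}

We write $\norm{\cdot}_p$ for $L^p$ norms. Our standing assumption only expresses that a shock profile exists.
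\begin{itemize}
\item[(Hf)] The flux $f=(F,G)$ is $C^\infty$-smooth, with $f(0)=f(1)=0$ and $F>0$ on $(0,1)$.
\end{itemize}
We fix a solution $U$ of \eqref{eq:prof}.

\subsection{General Shocks}

\begin{thm}\label{thm:main}
Suppose that $d\ge2$ and that (Hf) holds. Then there are probability densities $K_t$ on $\R^n$ with $\norm{K_t}_\infty\le(4\pi t)^{-n/2}$ that have the following property. Let $u$ be the solution of \eqref{eq:cl} with initial value $u_0\in L^\infty(\R^d)$, assume that $u_0-U\in L^1(\R^d)$ and put $m=\int(u_0-U)\,dx$. Then
\begin{equation}\label{eq:main}
 \lim_{t\to\infty}\norm{u(t)-U-m\,U'(\xi)K_t(y)}_1=0,\qquad \lim_{t\to\infty}\norm{u(t)-U}_\infty=0 .
\end{equation}
\end{thm}

In particular, any two such solutions satisfy
\[
 \lim_{t\to\infty}\norm{u(t)-\tilde u(t)}_1=\Big|\int(u_0-\tilde u_0)\,dx\Big| ,
\]
and $u(t)\to U$ in $L^1$ if and only if $m=0$.

\subsection{Lax Shocks}
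\begin{itemize}
\item[(HL)] We have $F'(0)>0>F'(1)$.
\end{itemize}
Under this condition we introduce the effective diffusion matrix (compare \cite{GM,HZ}) and its heat kernel,
\begin{equation}\label{eq:B}
 B=I+\int_0^1\frac{G(w)\otimes G(w)}{F(w)^2}\,dw,\qquad
 g_t(y)=\frac{\exp\big(-y\cdot B^{-1}y/(4t)\big)}{(4\pi t)^{n/2}(\det B)^{1/2}} .
\end{equation}

\begin{thm}\label{thm:lax}
Suppose that (Hf) and (HL) hold. Then \eqref{eq:main} holds with $g_t$ in place of $K_t$. If in addition
\begin{equation}\label{eq:trap}
 U(\xi-M)\le u_0(x)\le U(\xi+M),\qquad \int(1+|x|)\,|u_0-U|\,dx\le M
\end{equation}
for some $M>0$, then there is $C=C(f,U,M)$ so that for all $t\ge1$ we have
\begin{equation}\label{eq:rates}
 \norm{u(t)-U-m\,U'g_t}_1\le Ct^{-1/2},\qquad \norm{u(t)-U}_2\le Ct^{-n/4}.
\end{equation}
\end{thm}

The constant $M$ can be arbitrarily large. The rate $t^{-1/2}$ is optimal in general, since a translation in $y$ changes $g_t$ by this order in $L^1$.

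\subsection{Sonic Shocks}
Sonic shocks occur for non-convex fluxes, where they border rarefaction waves. We treat the generic planar case, an example being $f(u)=(u^2(1-u),u(1-u))$.
\begin{itemize}
\item[(HS)] We have $d=2$, $F'(0)=0$ and $F'(1)<0$, together with $\kappa:=\frac12F''(0)>0$ and $\gamma:=G'(0)\ne0$.
\end{itemize}
The integral in \eqref{eq:B} now diverges. Using principal branches, we define $S_t$ by
\begin{equation}\label{eq:S}
 \widehat S_t(k)=\int e^{-iky}S_t(y)\,dy=\exp\big(t\kappa^{-1}(i\gamma k)^{3/2}\big).
\end{equation}
This is a totally skewed stable density of index $3/2$, with $S_t(y)=t^{-2/3}S_1(t^{-2/3}y)$.

\begin{thm}\label{thm:sonic}
Suppose that (Hf) and (HS) hold. Then \eqref{eq:main} holds with $S_t$ in place of $K_t$.
\end{thm}

\section{Preliminaries}\label{sec:pre}

From now on (Hf) is in force. We use the following standard facts; see \cite{Ser}. Each $u_0\in L^\infty$ generates a unique bounded solution $\mathcal S_tu_0$ of \eqref{eq:cl}. It is smooth for $t>0$ and has a uniformly bounded gradient for $t\ge1$. The maps $\mathcal S_t$ preserve order. If $u_0-\tilde u_0\in L^1$, then $\mathcal S_tu_0-\mathcal S_t\tilde u_0$ has a constant integral and a non-increasing $L^1$ norm.

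We write $\rho=U'$. This is a probability density that tends to zero at $\pm\infty$. Since $\rho'=F'(U)\rho$, we have
\begin{equation}\label{eq:rho}
 \rho(\xi+s)\le e^{\ell|s|}\rho(\xi),\qquad \ell=\max_{[0,1]}|F'| .
\end{equation}
Our first result shows that values outside $[0,1]$ disappear. The reduction to the stability of constants is taken from \cite{FS}, and the decay argument from \cite{EZ}.

\begin{prop}\label{prp:over}
Suppose that $u_0\in L^\infty$ and $u_0-U\in L^1$, and write $u(t)=\mathcal S_tu_0$. Then
\[
 \norm{(u(t)-1)^+}_1+\norm{(-u(t))^+}_1\to0,\qquad t\to\infty .
\]
\end{prop}

\begin{proof}
The function $(u_0-1)^+$ is integrable, while $(1-u_0)^+$ is not. We can hence pick $0\le\phi\le(1-u_0)^+$ with $\int\phi=\int(u_0-1)^+$. The function $z_0=(u_0-1)^+-\phi$ lies in $L^1\cap L^\infty$, has mass zero and satisfies $u_0\le1+z_0$. It suffices to show that $z(t)=\mathcal S_t(1+z_0)-1$ tends to zero in $L^1$.

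The identity $\frac{d}{dt}\norm z_2^2=-2\norm{\nabla z}_2^2$ and Nash's inequality give $\norm{z(t)}_2^2\le C(1+t)^{-d/2}$. In the frame moving with velocity $f'(1)$, the flux is $O(z^2)$ up to a constant. Duhamel's formula yields
\[
 \norm{z(t)}_1\le\norm{e^{t\Delta}z_0}_1+C\int_0^t(t-\tau)^{-1/2}(1+\tau)^{-d/2}\,d\tau .
\]
Both terms tend to zero, because $\int z_0=0$ and $d\ge2$. The negative part of $u$ is treated in the same way.
\end{proof}

\begin{lem}\label{lem:nash}
Let $\mu$ be the uniform probability measure on an interval $[-R,R]$, or let $d\mu=\rho\,d\xi$ and assume (HL). Then there is $C$ so that every smooth and rapidly decaying $\theta:\R^d\to\R$ satisfies
\[
 \int\theta^2\,d\mu\,dy\le C\mathcal D+C\mathcal D^{\frac n{n+2}}\Big(\int|\theta|\,d\mu\,dy\Big)^{\frac4{n+2}},\qquad \mathcal D=\int|\nabla\theta|^2\,d\mu\,dy .
\]
\end{lem}

\begin{proof}
Both measures satisfy a Poincar\'e inequality. In the second case this follows from Hardy's inequality, as $\rho$ is comparable to an exponential on each half-line. Put $\bar\theta(y)=\int\theta\,d\mu$. Now apply the Poincar\'e inequality to $\theta-\bar\theta$ and Nash's inequality on $\R^n$ to $\bar\theta$.
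\end{proof}

\section{The Linearized Equation}\label{sec:lin}

The linearization of \eqref{eq:cl} around $U$ and its adjoint are
\[
 Lv=\Delta v-\dv\big(f'(U)v\big),\qquad L^*\Phi=\mathcal A\Phi+\Delta_y\Phi+a(\xi)\cdot\nabla_y\Phi ,
\]
where $a=G'(U)$ and $\mathcal A\Phi=\rho^{-1}\partial_\xi(\rho\,\partial_\xi\Phi)$. The semigroup $e^{tL}$ preserves mass and contracts $L^1$, while $e^{tL^*}$ contracts $L^\infty$. The latter belongs to the diffusion process
\begin{equation}\label{eq:sde}
\begin{gathered}
 dX_t=F'(U(X_t))\,dt+\sqrt2\,dW_t,\qquad Y_t=Y_0+A_t+\sqrt2\,\widetilde W_t,\\
 A_t=\int_0^ta(X_s)\,ds,
\end{gathered}
\end{equation}
with independent Brownian motions $W$ and $\widetilde W$. The process $X$ has generator $\mathcal A$ and is reversible with respect to $\rho$. We define $K_t$ to be the density of $Y_t$ when $Y_0=0$ and $X_0$ has density $\rho$. The Gaussian term in $Y_t$ gives $\norm{K_t}_\infty\le(4\pi t)^{-n/2}$.

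The main result of this section concerns the quantity
\[
 \eta(t)=\sup_{\norm\phi_\infty\le1}\norm{\nabla e^{tL^*}\phi}_\infty .
\]

\begin{prop}\label{prp:grad}
The following properties hold.
\begin{itemize}
\item[(i)] For every multi-index $\alpha$ we have $\norm{\partial_y^\alpha e^{tL^*}\phi}_\infty\le C_\alpha t^{-|\alpha|/2}\norm\phi_\infty$.
\item[(ii)] The function $\eta$ is non-increasing, satisfies $\eta(t)\le Ct^{-1/2}$ for $t\le1$ and tends to zero as $t\to\infty$.
\item[(iii)] If (HL) holds, then $\eta(t)\le Ct^{-1/2}$ for all $t>0$.
\end{itemize}
\end{prop}

\begin{cor}\label{cor:mass}
Every finite signed measure $\mu$ on $\R^d$ with total mass zero satisfies
\begin{equation}\label{eq:zero}
 \norm{e^{tL}\mu}_1\le\int\min\{2,\eta(t)|x|\}\,d|\mu|\to0,\qquad t\to\infty .
\end{equation}
In addition, every $v_0\in L^1$ with mass $m$ satisfies $\norm{e^{tL}v_0-m\rho K_t}_1\to0$.
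\end{cor}

\begin{proof}
Take $\norm\phi_\infty\le1$ and write $\Phi=e^{tL^*}\phi$. Then $\int\phi\,e^{tL}\mu=\int(\Phi(x)-\Phi(0))\,d\mu$, which gives \eqref{eq:zero}. For the second claim we may hence replace $v_0$ by the measure $\rho\otimes\delta_0$.

The function $e^{tL}(\rho\otimes\delta_0)$ is the density of $(X_t,Y_t)$ for stationary $X$ and $Y_0=0$. Reversing $X$ on $[0,t]$ does not change $A_t$, so this pair has the same law as $(X_0,Y_t)$. Its density is therefore $\rho(\xi)p_t(\xi,y)$, where $p_t(\xi,\cdot)$ is the density of $Y_t$ given $X_0=\xi$. Test functions $\phi=\phi(y)$ show that
\[
 \norm{p_t(\xi,\cdot)-p_t(\xi',\cdot)}_{L^1(\R^n)}\le\min\{2,\eta(t)|\xi-\xi'|\}.
\]
Since $K_t=\int\rho(\xi')p_t(\xi',\cdot)\,d\xi'$, the claim follows by dominated convergence.
\end{proof}

The proof of Proposition \ref{prp:grad} starts from the representation
\begin{equation}\label{eq:rep}
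 e^{tL^*}\phi(\xi,y)=\E\big[\phi_t(X_t,y+A_t)\mid X_0=\xi\big],\qquad \phi_t=e^{t\Delta_y}\phi .
\end{equation}
We also need a corrector $\Psi$, which we define by
\begin{equation}\label{eq:Psi}
 \Psi'=\frac{U(1-U)}{F(U)},\qquad\text{so that}\qquad \mathcal A\Psi=1-2U .
\end{equation}
We always have $\Psi'\ge1/(2\ell)$. Under (HL) the function $\Psi'$ is also bounded from above.

\begin{lem}\label{lem:couple}
There is $C$ so that $|\partial_\xi e^{tL^*}\phi(\xi,y)|\le C\,\Psi'(\xi)\,t^{-1/2}\norm\phi_\infty$ for all $t>0$.
\end{lem}

\begin{proof}
Let $\norm\phi_\infty\le1$ and $\xi>\xi'$. Run two copies $X$ and $X'$ of the first process in \eqref{eq:sde} from $\xi$ and $\xi'$. We let them move independently until their first meeting time $\sigma$, and together afterwards. Put $Z_t=\Psi(X_t)-\Psi(X'_t)\ge0$. For $t\le\sigma$, It\^o's formula and \eqref{eq:Psi} give
\[
 Z_t+2\int_0^t\big(U(X_s)-U(X'_s)\big)\,ds=Z_0+N_t .
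\]
Here $N$ is a continuous local martingale with $N_0=0$ and $d\langle N\rangle_t\ge c\,dt$ for some $c>0$. Both terms on the left are non-negative, so $Z_0+N_{t\wedge\sigma}$ is a non-negative supermartingale. Since $|a(X_s)-a(X_s')|\le C(U(X_s)-U(X'_s))$, we obtain
\[
 \E|A_t-A'_t|\le C\,\E\int_0^\sigma\big(U(X_s)-U(X'_s)\big)\,ds\le CZ_0 .
\]
Next, write $N$ as a time-changed Brownian motion. On the event $\{\sigma>t\}$, this Brownian motion stays above $-Z_0$ during $[0,ct]$. Hence $\mathbb P(\sigma>t)\le CZ_0t^{-1/2}$.

Using \eqref{eq:rep} and the bound $|\nabla_y\phi_t|\le Ct^{-1/2}$, we conclude that
\[
 |e^{tL^*}\phi(\xi,y)-e^{tL^*}\phi(\xi',y)|\le2\,\mathbb P(\sigma>t)+Ct^{-1/2}\E|A_t-A'_t|\le Ct^{-1/2}\big(\Psi(\xi)-\Psi(\xi')\big).
\]
The result follows by letting $\xi'\uparrow\xi$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prp:grad}]
Item (i) follows from \eqref{eq:rep}, and (iii) follows from (i) and Lemma \ref{lem:couple}. The function $\eta$ is non-increasing because $e^{tL^*}$ contracts $L^\infty$. The bound for $t\le1$ is the usual smoothing estimate for a bounded drift.

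It remains to show that $\eta(t)\to0$. Let $\norm\phi_\infty\le1$, fix $T\ge1$ and write $P_t=e^{t(\Delta+f'(1)\cdot\nabla)}$, with kernel $P_t(x,x')$. Duhamel's formula relative to $P_t$ gives
\[
 |\nabla e^{TL^*}\phi(x)|\le C_0T^{-1/2}+\int_0^T\eta(\tau)\int|\nabla_xP_{T-\tau}(x,x')|\,|f'(U(\xi'))-f'(1)|\,dx'\,d\tau ,
\]
where $C_0$ depends only on $d$. The double integral does not depend on $\phi$ or $y$. The inner integral is at most $C(T-\tau)^{-1/2}$ and vanishes as $\xi\to+\infty$, so the double integral also vanishes in this limit. The same argument with $f'(0)$ applies as $\xi\to-\infty$.

There is hence $R=R(T)$ so that $|\nabla e^{TL^*}\phi|\le2C_0T^{-1/2}$ for $|\xi|\ge R$. Replacing $\phi$ by $e^{(t-T)L^*}\phi$, we see that this bound persists for all $t\ge T$. For $|\xi|\le R$ we use (i) and Lemma \ref{lem:couple}. This shows that $\limsup_{t\to\infty}\eta(t)\le2C_0T^{-1/2}$, and $T$ is arbitrary.
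\end{proof}

\section{Large Disturbances}\label{sec:large}

In this section we consider initial data of the form
\begin{equation}\label{eq:class}
 u_0(x)=U\big(\xi+\theta_0(x)\big),\qquad \theta_0\in C_c^\infty(\R^d),\qquad|\theta_0|\le M,
\end{equation}
with an arbitrary $M$. The comparison principle shows that $u=U(\zeta)$, where $\zeta=\xi+\theta(x,t)$ and $|\theta|\le M$. We write $v=u-U$ and $v_0=u_0-U$, and we introduce
\[
 H(t)=\int_{\R^d}\int_\xi^\zeta(s-\xi)\rho(s)\,ds\,dx,\qquad D(t)=\int_{\R^d}\rho(\zeta)|\nabla\theta|^2\,dx .
\]
In view of \eqref{eq:rho}, we have
\begin{equation}\label{eq:equiv}
 |v|\asymp\rho(\xi)|\theta|,\qquad H\asymp\int\rho(\xi)\theta^2\,dx,\qquad D\asymp\int\rho(\xi)|\nabla\theta|^2\,dx,
\end{equation}
with constants that depend only on $M$ and $\ell$. In particular, $\int\rho|\theta|\,dx\le C\norm{v_0}_1$ and $\norm{v(t)}_2^2\le CH(t)$.

The next result compares the nonlinear flow with the linear flow, uniformly in time.

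\begin{prop}\label{prp:nf}
Suppose that \eqref{eq:class} holds. Then $H'=-D$, and for all $t\ge0$ and $T>0$ we have
\begin{equation}\label{eq:key}
\begin{split}
 \norm{e^{TL}v(t)-e^{(t+T)L}v_0}_1&\le\eta(T)H(t)+\eta(t+T)H(0)+\int_0^t\eta(t+T-\tau)D(\tau)\,d\tau\\
 &\le2\eta(T)H(0).
\end{split}
\end{equation}
\end{prop}

Let us first justify the integrations by parts below. The function $v$ solves a linear parabolic equation whose coefficients are smooth with bounded derivatives, and $v_0\in C_c^\infty$. On bounded time intervals, $v$ and its derivatives hence decay faster than any exponential in $|x|$. Since $\rho(\xi)\ge\rho(0)e^{-\ell|\xi|}$, the same holds for $\theta$ and its derivatives.

Observing that $\nabla u-(F(u),0)=\rho(\zeta)\nabla\theta$, we can rewrite \eqref{eq:cl} as
\begin{equation}\label{eq:div}
 \partial_tu=\dv\big(\rho(\zeta)\nabla\theta\big)-\rho(\zeta)\,a(\zeta)\cdot\nabla_y\theta .
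\end{equation}
Our main tool is the following exact identity.

\begin{lem}\label{lem:id}
Let $\Phi(s,y,t)$ be smooth and bounded, with bounded derivatives. Then the quantity
\[
 \mathcal P(t)=\int_{\R^d}\int_\xi^\zeta\Phi(s,y,t)\rho(s)\,ds\,dx
\]
satisfies
\begin{equation}\label{eq:id}
 \mathcal P'(t)=\int_{\R^d}\int_\xi^\zeta\big(\partial_t\Phi+L^*\Phi\big)(s,y,t)\,\rho(s)\,ds\,dx-\int_{\R^d}\partial_s\Phi(\zeta,y,t)\,\rho(\zeta)|\nabla\theta|^2\,dx .
\end{equation}
\end{lem}

\begin{proof}
Differentiating $\mathcal P$ produces the term with $\partial_t\Phi$, together with $\int\Phi(\zeta,y,t)\,\partial_tu\,dx$. We insert \eqref{eq:div} and use $\nabla\zeta\cdot\nabla\theta=\partial_\xi\theta+|\nabla\theta|^2$ to find
\[
 \int\Phi\,\partial_tu\,dx=-\int\rho\,\partial_s\Phi\,\big(\partial_\xi\theta+|\nabla\theta|^2\big)\,dx-\int\rho\,\big(\nabla_y\Phi+a\Phi\big)\cdot\nabla_y\theta\,dx .
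\]
Here $\rho$, $a$, $\Phi$ and the partial derivatives of $\Phi$ are all evaluated at $s=\zeta$.

For any smooth $q(s,y)$ that is bounded with bounded derivatives, we have
\[
 \partial_\xi\int_\xi^\zeta q\,ds=q(\zeta,y)\,\partial_\xi\theta+\int_\xi^\zeta\partial_sq\,ds,\qquad
 \partial_{y_j}\int_\xi^\zeta q\,ds=q(\zeta,y)\,\partial_{y_j}\theta+\int_\xi^\zeta\partial_{y_j}q\,ds ,
\]
and the left-hand sides integrate to zero over $\R^d$. We apply the first identity to $q=\rho\,\partial_s\Phi$ and the second to $q=\rho(\partial_{y_j}\Phi+a_j\Phi)$. The terms that are linear in $\nabla\theta$ then add up to
\[
 \int_{\R^d}\int_\xi^\zeta\big[\partial_s(\rho\,\partial_s\Phi)+\rho\,\Delta_y\Phi+\rho\,a\cdot\nabla_y\Phi\big]\,ds\,dx .
\]
The bracket equals $\rho L^*\Phi$, which proves \eqref{eq:id}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prp:nf}]
Using \eqref{eq:div}, we compute
\[
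 H'=\int\theta\,\partial_tu\,dx=-D-\int\dv_y\Big(\int_\xi^\zeta(s-\xi)\rho(s)a(s)\,ds\Big)dx=-D .
\]
Now take $\norm\phi_\infty\le1$ and put $\Phi(\tau)=e^{(t+T-\tau)L^*}\phi$ for $0\le\tau\le t$. The first term on the right of \eqref{eq:id} vanishes, so
\[
 |\mathcal P(t)-\mathcal P(0)|\le\int_0^t\eta(t+T-\tau)D(\tau)\,d\tau .
\]
Since $v=\int_\xi^\zeta\rho(s)\,ds$, we also have
\[
 \Big|\mathcal P(\tau)-\int\Phi(\tau)v(\tau)\,dx\Big|=\Big|\int_{\R^d}\int_\xi^\zeta\big[\Phi(s,y,\tau)-\Phi(\xi,y,\tau)\big]\rho(s)\,ds\,dx\Big|\le\eta(t+T-\tau)H(\tau).
\]
We use this at $\tau=0$ and $\tau=t$, noting that $\int\Phi(t)v(t)=\int\phi\,e^{TL}v(t)$ and $\int\Phi(0)v_0=\int\phi\,e^{(t+T)L}v_0$. The supremum over $\phi$ gives the first inequality in \eqref{eq:key}. The second holds because $\eta$ is non-increasing and $\int_0^tD=H(0)-H(t)$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

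In view of Corollary \ref{cor:mass}, the main task is to establish the following result.

\begin{prop}\label{prp:asylin}
For every $u_0\in L^\infty$ with $u_0-U\in L^1$, we have
\[
 \Lambda(u_0):=\limsup_{t\to\infty}\norm{\mathcal S_tu_0-U-e^{tL}(u_0-U)}_1=0 .
\]
\end{prop}

We first remove the smoothing factor $e^{TL}$ from \eqref{eq:key}.

\begin{lem}\label{lem:window}
Suppose that \eqref{eq:class} holds and fix $T>0$. Then
\begin{equation}\label{eq:window}
 \norm{v(t+T)-e^{TL}v(t)}_1\le C\int_0^T\eta(T-\tau)\norm{v(t+\tau)}_2^2\,d\tau ,
\end{equation}
and the right-hand side tends to zero as $t\to\infty$.
\end{lem}

\begin{proof}
We have $\partial_tv=Lv-\dv\mathcal N$ with $|\mathcal N|\le Cv^2$, so \eqref{eq:window} follows from Duhamel's formula. For every $R>0$, Lemma \ref{lem:nash} and \eqref{eq:equiv} give
\[
 \norm v_2^2\le C\int\rho^2\theta^2\,dx\le C_R\big(D+D^{\frac n{n+2}}\big)+CH(0)\sup_{|\xi|\ge R}\rho(\xi).
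\]
The function $D$ is integrable on $[0,\infty)$ and the supremum vanishes as $R\to\infty$. It follows that $\int_t^{t+T}\norm v_2^2\,d\tau\to0$. This suffices, since $\norm v_2$ is bounded and $\eta$ is integrable on $(0,T)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prp:asylin}]
For data of the form \eqref{eq:class}, Lemma \ref{lem:window} and \eqref{eq:key} give $\Lambda(u_0)\le2\eta(T)H(0)$ for every $T$. Hence $\Lambda(u_0)=0$ by Proposition \ref{prp:grad}.

Both flows contract $L^1$, so $|\Lambda(u_0)-\Lambda(\tilde u_0)|\le2\norm{u_0-\tilde u_0}_1$. Any $u_0\in U+L^1$ with values in $[0,1]$ is an $L^1$ limit of data of the form \eqref{eq:class}. Indeed, we can replace $u_0$ by $U$ outside a large ball, truncate it away from $0$ and $1$ inside this ball and mollify the resulting phase. Thus $\Lambda$ vanishes on all such data.

Finally, let $u_0$ be general. The function $\mathcal S_Tu_0-U-e^{TL}(u_0-U)$ has mass zero, so \eqref{eq:zero} shows that $\Lambda(u_0)=\Lambda(\mathcal S_Tu_0)$. Comparing $\mathcal S_Tu_0$ with its truncation to $[0,1]$, we find
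\[
 \Lambda(u_0)\le2\norm{(\mathcal S_Tu_0-1)^+}_1+2\norm{(-\mathcal S_Tu_0)^+}_1 .
\]
By Proposition \ref{prp:over}, the right-hand side vanishes as $T\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The first limit in \eqref{eq:main} follows from Proposition \ref{prp:asylin} and Corollary \ref{cor:mass}. Since $\norm{\rho K_t}_\infty\to0$, it implies that the integral of $|u(t)-U|$ over unit balls tends to zero uniformly. The second limit follows, because $\nabla(u-U)$ is bounded for $t\ge1$.
\end{proof}

\section{The Transverse Profile}\label{sec:prof}

We now identify $K_t$.

\begin{prop}\label{prp:gauss}
Suppose that (HL) holds. Then there is $C$ so that every $v_0\in L^1$ with mass $m$ satisfies
\[
 \norm{e^{tL}v_0-m\rho g_t}_1\le Ct^{-1/2}\int(1+|x|)|v_0|\,dx,\qquad t\ge1 .
\]
In particular, $\norm{K_t-g_t}_1\to0$.
\end{prop}

\begin{prop}\label{prp:stable}
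Suppose that (HS) holds. Then $\norm{K_t-S_t}_1\to0$.
\end{prop}

In both cases we follow \cite{HHV} and add correctors to a transverse kernel until the residual is integrable in time. It is convenient to use $w=U(\xi)\in(0,1)$ as a coordinate. We then have $\rho\,d\xi=dw$ and $\mathcal A=\partial_w(F^2\partial_w)$, together with
\begin{equation}\label{eq:M}
 L(\rho h)=\rho\,\big[\mathcal Ah+\Delta_yh-G'(w)\cdot\nabla_yh\big].
\end{equation}

\subsection{Lax Shocks}

\begin{proof}[Proof of Proposition \ref{prp:gauss}]
Put $\lambda(w)=1+|\log w|+|\log(1-w)|$. By (HL) we have $F\asymp w(1-w)$ and $|\xi|\le C\lambda(w)$. We define a vector-valued corrector $\chi$ and a matrix-valued corrector $\psi$, both vanishing at $w=\frac12$, by
\[
 F^2\chi'=G,\qquad F^2\psi'=\int_0^w\big(B-I+G'\otimes\chi\big)\,dw' .
\]
We have $|\chi|\le C\lambda$. An integration by parts shows that $\int_0^1G'\otimes\chi\,dw=I-B$. The integral that defines $\psi'$ hence vanishes at $w=1$, which gives $|\psi|\le C\lambda^2$.

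Consider the Ansatz
\[
 \Gamma(t)=\rho\,\big[g_{t+1}+\chi\cdot\nabla g_{t+1}+\psi:\nabla^2g_{t+1}\big]
\]
and its residual $\mathcal R=\partial_t\Gamma-L\Gamma$. We use \eqref{eq:M} and $\partial_tg=B:\nabla^2g$. The first derivatives of $g$ cancel because $\mathcal A\chi=G'$. The second derivatives cancel because $\mathcal A\psi+I-G'\otimes\chi=B$. What remains is a finite sum of third and fourth derivatives of $g_{t+1}$, with coefficients that depend only on $\xi$ and are bounded by $C\rho\lambda^2$. Consequently,
\[
 \norm{\mathcal R(\tau)}_1\le C(1+\tau)^{-3/2},\qquad \mathcal R=\sum_{|\alpha|=2}\partial_y^\alpha\mathcal R_\alpha,\qquad\norm{\mathcal R_\alpha(\tau)}_1\le C(1+\tau)^{-1/2}.
\]
Duhamel's formula and Proposition \ref{prp:grad}(i) now give
\[
 \norm{\Gamma(t)-e^{tL}\Gamma(0)}_1\le C\int_0^{t/2}\frac{(1+\tau)^{-1/2}}{t-\tau}\,d\tau+C\int_{t/2}^t(1+\tau)^{-3/2}\,d\tau\le Ct^{-1/2}.
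\]
We also have $\norm{\Gamma(t)-\rho g_t}_1\le Ct^{-1/2}$. Finally, $\Gamma(0)$ has mass one and a finite first moment. The estimate follows by applying \eqref{eq:zero} and Proposition \ref{prp:grad}(iii) to $v_0-m\Gamma(0)$. The last claim follows from Corollary \ref{cor:mass}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lax}]
The first statement follows from Theorem \ref{thm:main} and Proposition \ref{prp:gauss}. By approximation and $L^1$ contraction, it suffices to prove \eqref{eq:rates} for data that satisfy both \eqref{eq:trap} and \eqref{eq:class}, with constants that do not depend on $\theta_0$.

By \eqref{eq:equiv} we have $H(0)\le C$ and $\int\rho|\theta|\,dx\le C$. Lemma \ref{lem:nash} gives $H\le C(D+D^{n/(n+2)})$. Since $H$ is bounded, this implies $H'=-D\le-cH^{1+2/n}$, and therefore
\[
 \norm{v(t)}_2^2\le CH(t)\le C(1+t)^{-n/2}.
\]
We now use \eqref{eq:window} and \eqref{eq:key} with $T=1$, splitting the integral in \eqref{eq:key} at $t/2$. This gives
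\[
 \norm{v(t+1)-e^{(t+1)L}v_0}_1\le CH(t/2)+C\eta(1+t/2)H(0)\le C(1+t)^{-1/2}.
\]
Proposition \ref{prp:gauss} completes the proof.
\end{proof}

\subsection{Sonic Shocks}

We now assume (HS). The corrector $\chi$ above grows like $w^{-2}$ as $w\downarrow0$, so it must be cut off in a way that depends on the transverse frequency $k$. For $0<|k|\le1$ we write
\[
 \nu=\kappa^{-1}(i\gamma k)^{1/2},\qquad \beta=i\gamma k\nu,\qquad r(w)=w^{-1/2}+(1-w)^{-1/2}.
\]
Note that $\widehat S_t=e^{t\beta}$. We say that a function $b(w,k)$ has \emph{order} $\alpha$ if
\[
 |b|+|k\,\partial_kb|\le C|k|^\alpha r(w),\qquad 0<w<1,\quad 0<|k|\le1 .
\]

\begin{lem}\label{lem:symbol}
There is a smooth function $\varphi(w,k)$ so that $\varphi-1$ has order $\frac14$, while
\[
 \mathcal R:=\mathcal A\varphi-\big(ikG'+k^2+\beta\big)\varphi
\]
has order $\frac74$.
\end{lem}

\begin{proof}
Put $z=\nu/w$ and $E=e^{-z}$. Since $|\arg z|=\pi/4$, the functions $|z|^p|E|$ are bounded for all $p\ge0$. The operator $k\partial_k$ acts on functions of $z$ as $\frac12z\partial_z$, so each bound below persists after it is applied.

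We start with
\[
 \varphi_0=(1+z)E,\qquad \partial_w\varphi_0=\frac{ik\gamma}{\kappa^2w^3}\,E .
\]
Since $|\varphi_0-1|\le C|z|^{1/2}$, the function $\varphi_0-1$ has order $\frac14$. Next, introduce
\[
 Q(w)=\frac{G(w)}w-\gamma(1-w),
\]
which is smooth on $[0,1]$ and vanishes at both end points. We define $\varphi$ by
\[
 F^2\partial_w\varphi=ik\,(G+\nu Q)E,\qquad\varphi(\tfrac12,k)=\varphi_0(\tfrac12,k).
\]
The hypothesis (HS) gives
\[
 \Big|\frac G{F^2}-\frac\gamma{\kappa^2w^3}\Big|\le\frac C{w^2}+\frac C{1-w},\qquad\Big|\frac Q{F^2}\Big|\le\frac C{w^3}+\frac C{1-w}.
\]
Using $(1+|z|)|E|\le C|z|^{-1/2}$ for the terms that are singular at $w=0$, we find
\[
 |\partial_w(\varphi-\varphi_0)|\le C|k|^{3/4}\big(w^{-3/2}+(1-w)^{-1}\big).
\]
Integrating from $w=\frac12$, we see that $\varphi-\varphi_0$ has order $\frac34$. This proves the first claim.

For the second claim we compute
\begin{align*}
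 \mathcal A\varphi&=ikE\Big[G'+\nu Q'+\frac{\nu G}{w^2}+\frac{\nu^2Q}{w^2}\Big],\\
 (ikG'+\beta)\varphi_0&=ikE\Big[G'+\frac{\nu G'}w+\gamma\nu+\frac{\gamma\nu^2}w\Big].
\end{align*}
Since $Q'=G'/w-G/w^2+\gamma$, the terms of degree zero and one in $\nu$ cancel. We are left with
\[
 \mathcal R=ik\nu\,zE\Big(\frac Qw-\gamma\Big)-(ikG'+\beta)(\varphi-\varphi_0)-k^2\varphi .
\]
The function $Q/w$ is bounded and $|zE|\le C|z|^{1/2}$. Each of the three terms hence has order $\frac74$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prp:stable}]
Fix an even cut-off $\vartheta\in C_c^\infty(-1,1)$ that equals one near $k=0$. For a function $b(w,k)$, we write
\[
 [b]_t(\xi,y)=\frac{\rho(\xi)}{2\pi}\int e^{iky}\,b(U(\xi),k)\,\vartheta(k)\,e^{t\beta(k)}\,dk .
\]
We claim that if $b$ has order $\alpha>0$, then
\begin{equation}\label{eq:mult}
 \norm{[b]_t}_1\le Ct^{-2\alpha/3},\qquad t\ge1 .
\end{equation}
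To see this, decompose the integrand smoothly into dyadic pieces with $|k|\asymp2^j$. We apply the elementary inequality $\norm h_{L^1(\R)}^2\le C\Vert\hat h\Vert_2\Vert\hat h'\Vert_2$ to each piece, noting that $\operatorname{Re}\beta=-c|k|^{3/2}$ with $c>0$. For fixed $\xi$, the $j$-th piece then has $L^1$ norm at most
\[
 C\rho(\xi)\,r(U(\xi))\,2^{j\alpha}\exp\big(-c't2^{3j/2}\big)
\]
for some $c'>0$. Summing over $j$ and using $\int_0^1r\,dw<\infty$ gives \eqref{eq:mult}.

Now put $\Gamma(t)=[\varphi]_t$. This function has mass one, since $\varphi\to1$ as $k\to0$. By scaling we have $\norm{[1]_t-\rho S_t}_1\to0$, so \eqref{eq:mult} shows that $\norm{\Gamma(t)-\rho S_t}_1\to0$. In addition, \eqref{eq:M}, \eqref{eq:mult} and Lemma \ref{lem:symbol} give
\[
 \norm{\partial_t\Gamma-L\Gamma}_1=\norm{[\mathcal R]_t}_1\le Ct^{-7/6}.
\]
For $t\ge t_0\ge1$, Duhamel's formula hence yields
\[
 \norm{\Gamma(t)-e^{(t-t_0)L}\Gamma(t_0)}_1\le Ct_0^{-1/6}.
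\]
Take any $v_0\in L^1$ with mass one. Applying \eqref{eq:zero} to $\Gamma(t_0)-e^{t_0L}v_0$ and using Corollary \ref{cor:mass}, we obtain
\[
 \limsup_{t\to\infty}\norm{\rho K_t-\rho S_t}_1\le Ct_0^{-1/6}.
\]
This completes the proof, as $t_0$ is arbitrary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sonic}]
Combine Theorem \ref{thm:main} with Proposition \ref{prp:stable}.
\end{proof}

\section{Discussion}\label{sec:disc}

Theorem \ref{thm:main} covers every planar shock and every bounded integrable perturbation. The reason that size plays no role is visible in \eqref{eq:key}: the entire accumulated effect of the nonlinearity is controlled by the initial entropy, and the linear flow erases it.

The finer statements are more limited. The rates \eqref{eq:rates} are proved only for Lax shocks and for data between two translates of the profile. For sonic shocks, we identified $K_t$ only in the plane and under the condition (HS). Other sonic shocks are covered by Theorem \ref{thm:main}, with $K_t$ given by \eqref{eq:sde}. We expect a tangency of order $p\ge2$ of $F$ at an end state where $G'\ne0$ to produce a stable law of index $1+\frac1{2(p-1)}$, but we have not proved this for $p>2$.

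Finally, our arguments use the comparison principle and the $L^1$ contraction throughout, so they do not extend to systems. Monotone finite difference schemes share both properties. It would be interesting to know whether their discrete shock profiles admit an analogue of \eqref{eq:id}, which would bring the method to the lattice setting of \cite{HHV}.

\begin{thebibliography}{99}
\small
\bibitem{BHM} H. Berestycki, F. Hamel and H. Matano, Bistable traveling waves around an obstacle. \emph{Comm. Pure Appl. Math.} 62 (2009).
\bibitem{CW} M.-F. Chen and F.-Y. Wang, Estimation of spectral gap for elliptic operators. \emph{Trans. Amer. Math. Soc.} 349 (1997).
\bibitem{Dal} A.-L. Dalibard, Kinetic formulation for heterogeneous parabolic conservation laws. \emph{Asymptot. Anal.} 46 (2006).
\bibitem{DK} A.-L. Dalibard and M.-J. Kang, Existence and stability of planar shocks of viscous scalar conservation laws with space-periodic flux. \emph{J. Math. Pures Appl.} 107 (2017).
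\bibitem{EZ} M. Escobedo and E. Zuazua, Large time behavior for convection-diffusion equations in $\R^N$. \emph{J. Funct. Anal.} 100 (1991).
\bibitem{FT} N. Fournier and C. Tardif, One dimensional critical kinetic Fokker--Planck equations, Bessel and stable processes. \emph{Comm. Math. Phys.} 381 (2021).
\bibitem{FS} H. Freist\"uhler and D. Serre, $L^1$ stability of shock waves in scalar viscous conservation laws. \emph{Comm. Pure Appl. Math.} 51 (1998).
\bibitem{Go} J. Goodman, Stability of viscous scalar shock fronts in several dimensions. \emph{Trans. Amer. Math. Soc.} 311 (1989).
\bibitem{GM} J. Goodman and J. R. Miller, Long-time behavior of scalar viscous shock fronts in two dimensions. \emph{J. Dynam. Differential Equations} 11 (1999).
\bibitem{HZ} D. Hoff and K. Zumbrun, Asymptotic behavior of multidimensional scalar viscous shock fronts. \emph{Indiana Univ. Math. J.} 49 (2000).
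\bibitem{HHV} A. Hoffman, H. J. Hupkes and E. S. Van Vleck, Entire solutions for bistable lattice differential equations with obstacles. \emph{Mem. Amer. Math. Soc.} 250 (2017); arXiv preprint, 2013.
\bibitem{IO} A. M. Il'in and O. A. Oleinik, Asymptotic behavior of solutions of the Cauchy problem for some quasilinear equations for large values of the time. \emph{Mat. Sb.} 51 (1960).
\bibitem{KO} M.-J. Kang and H. Oh, $L^2$ decay for large perturbations of viscous shocks for multi-D Burgers equation. arXiv preprint, 2024.
\bibitem{KVW} M.-J. Kang, A. Vasseur and Y. Wang, $L^2$-contraction of large planar shock waves for multi-dimensional scalar viscous conservation laws. \emph{J. Differential Equations} 267 (2019).
\bibitem{LP} G. Lebeau and M. Puel, Diffusion approximation for Fokker Planck with heavy tail equilibria: a spectral method in dimension 1. \emph{Comm. Math. Phys.} 366 (2019).
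\bibitem{LR} T. Lindvall and L. C. G. Rogers, Coupling of multidimensional diffusions by reflection. \emph{Ann. Probab.} 14 (1986).
\bibitem{LPT} P.-L. Lions, B. Perthame and E. Tadmor, A kinetic formulation of multidimensional scalar conservation laws and related equations. \emph{J. Amer. Math. Soc.} 7 (1994).
\bibitem{OR} S. Osher and J. Ralston, $L^1$ stability of travelling waves with applications to convective porous media flow. \emph{Comm. Pure Appl. Math.} 35 (1982).
\bibitem{Ser} D. Serre, $L^1$-stability of nonlinear waves in scalar conservation laws. In \emph{Handbook of Differential Equations: Evolutionary Equations}, Vol. I, North-Holland, 2004.
\bibitem{SW} R. Shi and W. Wang, Nonlinear stability of large perturbation around the viscous shock wave for the 2-D scalar viscous conservation law. \emph{Indiana Univ. Math. J.} 65 (2016).
\end{thebibliography}

\end{document}
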